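\documentclass[a4paper,11pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{intro-theorem}{Theorem}
\newtheorem{intro-corollary}[intro-theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\pfr}{\mathfrak{p}}
\newcommand{\QQbar}{\overline{\QQ}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}

\title{Manin's problem\\ for cohomology of odd degree}
\author{Claude}
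\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, for every prime $p$ and every odd integer $n$, which Newton polygons occur in the $n$-th crystalline cohomology of smooth projective varieties in characteristic $p$. They are exactly the symmetric polygons with slopes in $[0,n]$. The given polygon is realized by the whole cohomology group, with no additional summand. For $n=1$ this is Manin's conjecture, proved by Honda and Serre.

For $p>2$ we prove an integral version: every symmetric monomial $F$-crystal of odd weight $n$ is the $n$-th crystalline cohomology of a variety without torsion in its cohomology. It follows that every symplectic $F$-zip of odd weight $n$ is an $n$-th de Rham cohomology group.
\end{abstract}

\section*{Introduction}

\subsection*{Starting point: Degree one}

Let $k$ be an algebraically closed field of characteristic $p>0$ and let $W$ be its ring of Witt vectors. For a smooth projective variety $X$ over $k$ we write $H^n(X)$ for $H^n_{\rm cris}(X/W)$. By the Dieudonn\'e--Manin classification, the isocrystal $H^n(X)[1/p]$ is determined by its Newton polygon. We record the polygon as the function $\nu$ that sends $\lambda\in\QQ$ to the multiplicity of the slope $\lambda$. Thus a \emph{Newton polygon} is a function $\nu\colon\QQ\to\ZZ_{\geq0}$ with finite support such that $\lambda\nu(\lambda)\in\ZZ$ for all $\lambda$.

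The slopes of $H^n(X)$ are non-negative. Poincar\'e duality and the hard Lefschetz theorem (\cite{KM}) show that they are permuted by $\lambda\mapsto n-\lambda$. Hence $\nu$ is \emph{symmetric of weight $n$}, by which we mean
\[
\nu(\lambda)=0\ \text{ for }\lambda\notin[0,n],\qquad \nu(\lambda)=\nu(n-\lambda)\ \text{ for all }\lambda .
\]
For $n=1$ the converse is known, together with a version modulo $p$.
\begin{enumerate}
\item[(1)] Every symmetric Newton polygon of weight $1$ comes from an abelian variety. This was conjectured by Manin (\cite{Ma}) and proved by Honda and Serre using complex multiplication (\cite{Ho}, \cite{Ta}). Oort gave a second proof by deformation theory (\cite{Oo1}).
\item[(2)] Every Ekedahl--Oort stratum of the moduli space of principally polarized abelian varieties is non-empty (\cite{Oo2}). In the language of \cite{MW}, every symplectic $F$-zip of weight $1$ is the first de Rham cohomology of an abelian variety.
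\end{enumerate}
Manin's question makes sense in every degree. It follows easily from (1) that a symmetric polygon of weight $n$ occurs as a \emph{part} of $H^n$ of some abelian variety. The problem is to remove the rest of the cohomology.

\subsection*{Main results}

We solve this problem in all odd degrees.

\begin{intro-theorem}\label{IntroNewton}
Let $n\geq1$ be odd and let $\nu$ be a Newton polygon. Then $\nu$ is the Newton polygon of $H^n(X)$ for some smooth projective variety $X$ over $k$ if and only if $\nu$ is symmetric of weight $n$.

In this case $X$ can be chosen to be defined over a finite field, to have dimension $n+1$, and to satisfy $H^j(X)[1/p]=0$ for all odd $j<n$.
\end{intro-theorem}

For example, for all $p$ and all $0\leq a<3h/2$ with $a$ prime to $h$, there is a smooth projective fourfold with $b_3=2h$ whose slopes in degree three are $a/h$ and $3-a/h$.

For odd $p$ we can also prescribe the lattice. A crystal is called \emph{monomial} if it has a basis that Frobenius permutes up to powers of $p$. The notion of a symmetric monomial crystal of weight $n$ is made precise in Definition~\ref{DefDatum}.

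\begin{intro-theorem}\label{IntroCrystal}
Let $p>2$, let $n\geq1$ be odd, and let $M$ be a symmetric monomial crystal of weight $n$. There is a smooth projective variety $X$ over $k$ with the following properties.
\begin{enumerate}
\item[(1)] $H^n(X)\cong M$ as $F$-crystals, and $H^j(X)=0$ for all odd $j<n$.
\item[(2)] The crystalline cohomology of $X$ is torsion free in all degrees, and the Hodge spectral sequence of $X$ degenerates at $E_1$.
\end{enumerate}
\end{intro-theorem}

This extends assertion (2) above to all odd weights.

\begin{intro-corollary}\label{IntroZip}
Let $p>2$ and let $n\geq1$ be odd. Every symplectic $F$-zip of weight $n$ over $k$ is isomorphic, as an $F$-zip, to $H^n_{\rm dR}(X/k)$ for a smooth projective variety $X$ as in Theorem~\ref{IntroCrystal}(2).
\end{intro-corollary}

The closest earlier result in higher degree that we know concerns Hodge numbers. Schreieder (\cite{Sch}) proved that over $\CC$ every symmetric sequence of Hodge numbers of odd weight $n$ is that of $H^n$ of a smooth projective variety. Reducing such a variety at a prime where it is ordinary gives a polygon with integral slopes. Theorem~\ref{IntroNewton} allows arbitrary denominators and every $p$. In characteristic $p$, van Dobben de Bruyn and Paulsen (\cite{DP}) solved the construction problem for Hodge numbers modulo an integer.

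Like Schreieder, we take the invariants of a finite group in the cohomology of a product, and we make the action free by the method of Godeaux and Serre (\cite{Se}). As in Honda's work, the slopes come from complex multiplication. The desired crystal is a tensor product, over the ring of integers of a CM field $K$, of the first cohomology groups of $n$ abelian varieties (Section~\ref{SecCM}). The main step is to isolate this tensor product by a finite group, although $K$ usually contains no roots of unity other than $\pm1$. We use a representation whose character field is exactly $K$, so that Schur's lemma forces the $n$ embeddings of $K$ to agree (Section~\ref{SecGroup}). This requires $K$ to be abelian over $\QQ$, and we construct enough such fields in the appendix.

We do not settle the case of even degree (Remark~\ref{EvenDegree}), and we do not realize lattices that are not monomial.

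\bigskip

\noindent{\itshape Notation}. The Frobenius of $W$ is denoted by $\sigma$. A \emph{crystal} is a finite free $W$-module with an injective $\sigma$-linear endomorphism $F$. Unadorned tensor products are over $\ZZ$. Crystalline cohomology commutes with extension of the ground field, so all varieties will be constructed over $\overline{\FF}_p$. We identify this field with the residue field of $\QQbar_p$ and fix an embedding $\QQbar\subset\QQbar_p$.

\section{Monomial crystals}

\subsection{Crystals attached to permutations}

Let $\Sigma$ be a finite set, let $s$ be a permutation of $\Sigma$, and let $w\colon\Sigma\to\ZZ_{\geq0}$ be a map. We define the crystal
\[
M(\Sigma,s,w):=\bigoplus_{\tau\in\Sigma}We_\tau,\qquad Fe_\tau=p^{w(\tau)}e_{s\tau}.
\]
A cycle of $s$ of length $h$ contributes one slope with multiplicity $h$, namely the average of $w$ over the cycle.

\begin{lemma}\label{Units}
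Let $M$ be a crystal with basis $(e_\tau)_{\tau\in\Sigma}$ such that $Fe_\tau=u_\tau p^{w(\tau)}e_{s\tau}$ with $u_\tau\in W^\times$. Then $M\cong M(\Sigma,s,w)$.
\end{lemma}

\begin{proof}
We may assume that $s$ is a cycle of length $h$. Rescaling the basis vectors one after another makes all units but one equal to $1$. Rescaling the first vector by $x\in W^\times$, and the others accordingly, multiplies the last unit by $\sigma^h(x)/x$. Every element of $W^\times$ has this form because $k$ is algebraically closed.
\end{proof}

\begin{definition}\label{DefDatum}
A \emph{datum of weight $n$} is a tuple $(\Sigma,s,c,w)$. Here $(\Sigma,s,w)$ is as above, and $c$ is an involution of $\Sigma$ without fixed points which commutes with $s$ and satisfies
\[
w(\tau)+w(c\tau)=n\qquad\text{for all }\tau\in\Sigma .
\]
A crystal isomorphic to $M(\Sigma,s,w)$ for such a datum is called a \emph{symmetric monomial crystal of weight $n$}.
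\end{definition}

Every datum is a disjoint union of data on which $\langle s,c\rangle$ acts transitively. A transitive datum has $2h$ elements for some $h\geq1$, and $(\Sigma,s,c)$ is determined up to isomorphism by $h$ and by which of the following two cases occurs.
\begin{itemize}
\item[(S)] The permutation $s$ has two cycles of length $h$, and $c$ exchanges them.
\item[(I)] The permutation $s$ is one cycle of length $2h$, and $c=s^h$.
\end{itemize}

\subsection{Newton polygons and $F$-zips}

\begin{lemma}\label{Polygons}
Let $n$ be odd. Every symmetric Newton polygon of weight $n$ is a sum of polygons of the following two kinds:
\begin{enumerate}
\item[(a)] slopes $a/h$ and $n-a/h$, each with multiplicity $h$, where $a$ and $h$ are integers with $0\leq a<nh/2$;
\item[(b)] slope $n/2$ with multiplicity $2$.
\end{enumerate}
In case {\rm(a)} it is the polygon of a datum of type {\rm(S)} with $2h$ elements. In case {\rm(b)} it is the polygon of a datum of type {\rm(I)} with two elements.
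\end{lemma}

\begin{proof}
The multiplicity of a slope is divisible by its denominator, and $n/2$ has denominator $2$. This gives the decomposition. In case (a) choose $w$ on one cycle with values in $\{0,\dots,n\}$ and with sum $a$. Its values on the other cycle are then determined. In case (b) take the values $(n-1)/2$ and $(n+1)/2$.
\end{proof}

Recall from \cite{MW} that an $F$-zip over $k$ is a finite-dimensional vector space with a descending filtration $C^\bullet$, an ascending filtration $D_\bullet$, and Frobenius-linear bijections $\varphi_i\colon C^i/C^{i+1}\to D_i/D_{i-1}$. We call it \emph{symplectic of weight $n$} if its graded pieces lie in degrees $0,\dots,n$ and it has a perfect alternating pairing with values in the one-dimensional $F$-zip of degree $n$.

The $F$-zip attached to $M(\Sigma,s,w)$ is the reduction of this crystal modulo $p$, with
\begin{equation}\label{StandardZip}
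C^i=\langle e_\tau\,;\,w(\tau)\geq i\rangle,\qquad D_i=\langle e_{s\tau}\,;\,w(\tau)\leq i\rangle,\qquad \varphi_{w(\tau)}(e_\tau)=e_{s\tau}.
\end{equation}

\begin{lemma}\label{Zips}
Let $p>2$. Every symplectic $F$-zip of weight $n$ is isomorphic, as an $F$-zip, to \eqref{StandardZip} for some datum of weight $n$.
\end{lemma}

\begin{proof}
In the classification of symplectic $F$-zips (\cite{MW}~Section~6, \cite{PWZ}~Section~8), each isomorphism class is represented by an element in the normalizer of a maximal torus of the group of symplectic similitudes. Explicitly, there is a symplectic basis $(e_\tau)$, adapted to both filtrations, which the maps $\varphi_i$ permute up to scalars. Let $s$ be this permutation, let $w(\tau)$ be the degree of $e_\tau$ for $C^\bullet$, and let $e_{c\tau}$ be the basis vector that pairs non-trivially with $e_\tau$. Compatibility with the pairing gives $sc=cs$ and $w(\tau)+w(c\tau)=n$. The scalars are removed as in Lemma~\ref{Units}.
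\end{proof}

\section{Tensor products of crystals with complex multiplication}\label{SecCM}

Let $K$ be a CM field with ring of integers $O$. Set $\Sigma:=\Hom(K,\QQbar_p)$, and let $c$ act on $\Sigma$ by composition with the complex conjugation of $K$. For a prime $\pfr$ of $K$ over $p$, let $\Sigma_\pfr\subset\Sigma$ be the set of embeddings that induce $\pfr$. If $p$ is unramified in $K$, then $\Sigma=\Hom(O,W)$. In this case we set $s\tau:=\sigma\circ\tau$, and the cycles of $s$ are the sets $\Sigma_\pfr$.

\subsection{Weight one}

Let $\Phi\subset\Sigma$ be a CM type. There is an abelian variety over $\QQbar$ of dimension $[K:\QQ]/2$ with an action of $O$ of type $\Phi$. It has good reduction (\cite{ST}~Theorem~6). We denote its reduction by $B_\Phi$ and set $N_\Phi:=H^1(B_\Phi)$.

By the formula of Shimura and Taniyama (\cite{Ta}~Lemme~5), the $\pfr$-part of $N_\Phi$ has rank $\#\Sigma_\pfr$ over $W$ and has the single slope
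\begin{equation}\label{Taniyama}
\#(\Phi\cap\Sigma_\pfr)/\#\Sigma_\pfr .
\end{equation}

\begin{lemma}\label{WeightOne}
The module $N_\Phi$ is free of rank one over $O\otimes W$. If $p$ is unramified in $K$, then $N_\Phi=\bigoplus_{\tau\in\Sigma}We_\tau$, where $O$ acts on $e_\tau$ through $\tau$, and $Fe_\tau$ is a unit times $pe_{s\tau}$ for $\tau\in\Phi$ and a unit times $e_{s\tau}$ for $\tau\notin\Phi$.
\end{lemma}

\begin{proof}
The ring $O_\pfr\otimes_{\ZZ_p}W$ is a product of discrete valuation rings that $\sigma$ permutes transitively. As $F$ is injective, the $\pfr$-part of $N_\Phi$ has the same rank over each factor. This rank is one, and $N_\Phi$ is torsion free. This proves the first assertion.

In the unramified case $F$ maps $We_\tau$ into $We_{s\tau}$, and its image contains $pN_\Phi$. The kernel of $F$ on $N_\Phi/pN_\Phi=H^1_{\rm dR}(B_\Phi)$ is $H^0(B_\Phi,\Omega^1)$, on which $O$ acts through the reductions of the elements of $\Phi$. The second assertion follows.
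\end{proof}

\subsection{Weight $n$}

Let $w\colon\Sigma\to\ZZ_{\geq0}$ satisfy $w(\tau)+w(c\tau)=n$. Choose a CM type $\Psi$, and for $i=1,\dots,n$ set
\[
\Phi_i:=\{\tau\in\Psi\,;\,w(\tau)\geq i\}\ \cup\ \{c\tau\,;\,\tau\in\Psi,\ w(\tau)<i\}.
\]
Each $\Phi_i$ is a CM type, and each $\tau\in\Sigma$ lies in exactly $w(\tau)$ of them. We write $B_i:=B_{\Phi_i}$ and $N_i:=N_{\Phi_i}$, and we define the crystal
\begin{equation}\label{DefN}
N(K,w):=N_1\otimes_{O\otimes W}\cdots\otimes_{O\otimes W}N_n .
\end{equation}

\begin{proposition}\label{WeightN}
\begin{enumerate}
\item[(1)] The $\pfr$-part of $N(K,w)$ has rank $\#\Sigma_\pfr$ over $W$. It has a single slope, equal to the average of $w$ over $\Sigma_\pfr$.
\item[(2)] If $p$ is unramified in $K$, then $N(K,w)\cong M(\Sigma,s,w)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma~\ref{WeightOne}, $N(K,w)$ is free of rank one over $O\otimes W$, which gives the rank. Its $\pfr$-part is a quotient of the tensor product over $W$ of the $\pfr$-parts of the $N_i$. That tensor product has a single slope, the sum of the numbers \eqref{Taniyama} for $\Phi_1,\dots,\Phi_n$. This proves (1).

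In the unramified case the vectors $e_\tau\otimes\dots\otimes e_\tau$ form a basis of $N(K,w)$. By Lemma~\ref{WeightOne}, $F$ sends the vector with index $\tau$ to a unit times $p^{w(\tau)}$ times the vector with index $s\tau$. Now (2) follows from Lemma~\ref{Units}.
\end{proof}

\section{Isolating the tensor product by a finite group}\label{SecGroup}

From now on $n$ is odd. We keep the notation of Section~\ref{SecCM} and assume in addition that $K$ is contained in a cyclotomic field $\QQ(\zeta_m)$.

\subsection{Lattices with character field $K$}

Let $\mu$ be the group of all roots of unity in $\QQ(\zeta_m)$, and set
\[
H:=\Gal(\QQ(\zeta_m)/K),\qquad \Delta:=\mu\rtimes H,\qquad U:=\ZZ[\zeta_m].
\]
Then $U$ is a finite projective $O$-module on which $\Delta$ acts $O$-linearly. The element $-1\in\mu$ acts as the scalar $-1$. For $\tau\in\Sigma$ we write $U_\tau:=U\otimes_{O,\tau}\QQbar_p$.

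\begin{lemma}\label{Irreducible}
The representations $U_\tau$ of $\Delta$ are irreducible and pairwise non-isomorphic.
\end{lemma}

\begin{proof}
As a representation of $\mu$, the space $U_\tau$ is the sum of the characters given by the embeddings of $\QQ(\zeta_m)$ that extend $\tau$. Different embeddings give different characters, because $\mu$ generates $\QQ(\zeta_m)$. So $U_\tau$ is multiplicity free over $\mu$, and it has no character in common with $U_{\tau'}$ for $\tau'\neq\tau$. The group $H$ permutes the extensions of $\tau$ transitively. Hence $U_\tau$ is irreducible.
\end{proof}

\begin{construction}\label{Lattices}
Set $G:=\Delta^{n-1}$. For $i<n$ let $U_i$ be the module $U$ with $G$ acting through its $i$-th factor, and let
\[
U_n:=\Hom_O(U_1\otimes_O\cdots\otimes_OU_{n-1},\,O).
\]
For $n=1$ this means that $G$ is trivial and $U_1=O$. All the $U_i$ are finite projective $O$-modules with an $O$-linear action of $G$.
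\end{construction}

The tensor product $U_1\otimes\dots\otimes U_n$ over $\ZZ$ is a module over $O^{\otimes n}$, and so is
\[
I:=(U_1\otimes\dots\otimes U_n)^G .
\]

\begin{lemma}\label{Diagonal}
The ring $O^{\otimes n}$ acts on $I$ through the multiplication map $O^{\otimes n}\to O$, and $I$ is an invertible $O$-module.
\end{lemma}

\begin{proof}
Decompose $I\otimes\QQbar_p$ into eigenspaces for $O^{\otimes n}$, indexed by $(\tau_1,\dots,\tau_n)\in\Sigma^n$. The representation $U_n\otimes_{O,\tau_n}\QQbar_p$ of $G$ is the external tensor product of $n-1$ copies of the dual of $U_{\tau_n}$. Hence the eigenspace with index $(\tau_1,\dots,\tau_n)$ is
\[
\bigotimes_{i<n}\Hom_\Delta(U_{\tau_n},U_{\tau_i}).
\]
By Lemma~\ref{Irreducible} and Schur's lemma, it has dimension one if $\tau_1=\dots=\tau_n$, and it is zero otherwise. As $I$ is torsion free, the $n$ actions of $O$ on $I$ agree, and $I$ is a torsion free $O$-module of rank one.
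\end{proof}

\subsection{The invariant cohomology}

We define abelian varieties with an action of $G$ by
\[
A_i:=\Hom_O(U_i,B_i),\qquad A:=A_1\times\dots\times A_n .
\]
If $U_i$ is the image of an idempotent endomorphism of $O^r$, then $A_i$ is the corresponding direct factor of $B_i^r$. By additivity of $H^1$ we have an isomorphism
\begin{equation}\label{HOne}
H^1(A_i)\cong N_i\otimes_OU_i .
\end{equation}
Here $F$ acts on the first factor and $G$ acts on the second.

\begin{proposition}\label{Invariants}
We have $H^j(A)^G=0$ for all odd $j<n$, and there is an isomorphism of crystals $H^n(A)^G\cong N(K,w)$.
\end{proposition}

\begin{proof}
The cohomology of an abelian variety is the exterior algebra on its $H^1$. By the K\"unneth formula, $H^j(A)$ is the direct sum of the $G$-stable submodules
\[
H^{d_1}(A_1)\otimes_W\dots\otimes_WH^{d_n}(A_n),\qquad d_1+\dots+d_n=j .
\]
For $i<n$, the element $-1$ of the $i$-th factor of $G$ acts as $-1$ on $A_i$ and on $A_n$, and trivially on the other factors of $A$. So it acts on the summand above by $(-1)^{d_i+d_n}$. All summands are torsion free. Hence a summand has non-zero invariants only if all $d_i$ have the same parity.

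Let $j$ be odd. Then all $d_i$ must be odd, which forces $j\geq n$. This proves the first assertion. For $j=n$ the only possibility is $d_1=\dots=d_n=1$.

Set $P:=N_1\otimes_W\dots\otimes_WN_n$. By \eqref{HOne} the remaining summand is
\[
P\otimes_{O^{\otimes n}}(U_1\otimes\dots\otimes U_n).
\]
By Lemma~\ref{WeightOne}, $P$ is free of rank one over $O^{\otimes n}\otimes W$, so it is flat over $O^{\otimes n}$. Invariants under a finite group commute with flat base change. Using Lemma~\ref{Diagonal} we obtain
\[
H^n(A)^G=P\otimes_{O^{\otimes n}}I=N(K,w)\otimes_OI .
\]
These identifications are compatible with $F$, which acts on $P$ and commutes with $O^{\otimes n}$. Finally, $I\otimes\ZZ_p$ is free of rank one over the semilocal ring $O\otimes\ZZ_p$. A generator gives an isomorphism of crystals $N(K,w)\otimes_OI\cong N(K,w)$.
\end{proof}

\begin{example}
Let $p=2$, $n=3$ and $K=\QQ(\zeta_7)$. There are two primes over $2$, each of degree $3$, and they are complex conjugate. Let $w$ take the values $1,0,0$ on one of the sets $\Sigma_\pfr$. Then $G=\mu_{14}\times\mu_{14}$ acts on a product $A$ of three abelian threefolds, and $H^3(A)^G$ has rank $6$ with slopes $1/3$ and $8/3$. In this example $H$ is trivial. For most denominators no cyclotomic field has the required degree, and $\Delta$ is then non-abelian.
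\end{example}

\section{Construction of the varieties}

\subsection{Free actions}

\begin{theorem}\label{Main}
Let $n$ be odd. For $\alpha$ in a finite index set, let $K_\alpha\subset\QQ(\zeta_{m_\alpha})$ be a CM field and let $w_\alpha$ be a function of weight $n$ on its set of embeddings, as in Section~\ref{SecCM}. Set $M:=\bigoplus_\alpha N(K_\alpha,w_\alpha)$. There is a smooth projective variety $X$ over $\overline{\FF}_p$ of dimension greater than $n$ with the following properties.
\begin{enumerate}
\item[(1)] $H^n(X)[1/p]\cong M[1/p]$, and $H^j(X)[1/p]=0$ for all odd $j<n$.
\item[(2)] Suppose that $p$ divides none of the numbers $2m_\alpha[\QQ(\zeta_{m_\alpha}):K_\alpha]$. Then {\rm(1)} holds without inverting $p$, the crystalline cohomology of $X$ is torsion free, and the Hodge spectral sequence of $X$ degenerates.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $(A_\alpha,G_\alpha)$ be the pair constructed from $(K_\alpha,w_\alpha)$ in Section~\ref{SecGroup}. Set $A:=\prod A_\alpha$ and $G:=\prod G_\alpha$. All cohomology groups involved are free over $W$, so the K\"unneth formula gives
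\[
H^*(A)^G=\bigotimes_\alpha H^*(A_\alpha)^{G_\alpha}.
\]
A product of homogeneous classes of odd total degree has a factor of odd degree. By Proposition~\ref{Invariants}, such a factor vanishes unless its degree is at least $n$. Therefore
\begin{equation}\label{Product}
H^j(A)^G=0\ \text{ for odd }j<n,\qquad H^n(A)^G\cong M .
\end{equation}

By \cite{Se}~Proposition~15 there is a smooth complete intersection $Y$ of dimension $n+1$ in a projective space on which $G$ acts linearly, such that $Y$ is $G$-stable and the action on $Y$ is free. The variety $Y$ lifts to a smooth complete intersection over $W$. By \cite{De}~Th\'eor\`eme~1.5 its crystalline cohomology is torsion free and its Hodge spectral sequence degenerates. Moreover, for $j\leq n$ the group $H^j(Y)$ vanishes if $j$ is odd, and is generated by a power of the hyperplane class if $j$ is even. In particular $G$ acts trivially on it.

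Let $G$ act diagonally on $A\times Y$. For odd $j\leq n$ we find
\[
H^j(A\times Y)^G=\bigoplus_{i\geq0}H^{j-2i}(A)^G\otimes_WH^{2i}(Y).
\]
By \eqref{Product} this is zero for $j<n$, and it is isomorphic to $M$ for $j=n$.

The action on $A\times Y$ is free. Hence $X:=(A\times Y)/G$ is a smooth projective variety, and $A\times Y\to X$ is a finite \'etale Galois cover. By the Hochschild--Serre spectral sequence, the map $H^*(X)\to H^*(A\times Y)^G$ becomes an isomorphism after inverting the order of $G$. This proves (1).

Under the hypothesis of (2), the order of $G$ is prime to $p$. Then the crystalline, de Rham and Hodge cohomology groups of $X$ are the $G$-invariant direct summands of those of $A\times Y$. The variety $A\times Y$ has torsion free crystalline cohomology and a degenerate Hodge spectral sequence, because both factors do. This proves (2).
\end{proof}

\subsection{Proofs of the main results}

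\begin{proof}[Proof of Theorem~\ref{IntroCrystal}]
Write $M$ as a direct sum of crystals attached to transitive data $(\Sigma_\alpha,s,c,w_\alpha)$, where $\Sigma_\alpha$ has $2h_\alpha$ elements. Let $K_\alpha$ be a CM field of degree $2h_\alpha$ as in Proposition~\ref{Fields}(1) if the datum has type (S), and as in Proposition~\ref{Fields}(2) if it has type (I).

The prime $p$ is unramified in $K_\alpha$, and the set of embeddings of $K_\alpha$ with its permutations $s$ and $c$ is isomorphic to $(\Sigma_\alpha,s,c)$. So we may regard $w_\alpha$ as a function on this set. Proposition~\ref{WeightN}(2) gives $N(K_\alpha,w_\alpha)\cong M(\Sigma_\alpha,s,w_\alpha)$. The fields satisfy the hypothesis of Theorem~\ref{Main}(2), which yields the variety $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{IntroNewton}]
The necessity of the condition was recalled in the introduction. Let $\nu$ be symmetric of weight $n$, and decompose it as in Lemma~\ref{Polygons}.

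For a summand of kind (a), Proposition~\ref{Fields} provides an abelian CM field $K$ of degree $2h$ with exactly two primes $\pfr\neq\bar\pfr$ over $p$. The set $\Sigma_\pfr$ has $h$ elements. Choose $w$ on $\Sigma_\pfr$ with values in $\{0,\dots,n\}$ and with sum $a$, and extend it to $\Sigma$ by $w(c\tau)=n-w(\tau)$. For a summand of kind (b), let $K$ be an imaginary quadratic field in which $p$ is inert, and let $w$ take the values $(n\pm1)/2$. In both cases $N(K,w)$ has the required Newton polygon by Proposition~\ref{WeightN}(1).

Theorem~\ref{Main}(1) now gives a variety over $\overline{\FF}_p$ of dimension at least $n+1$ with the desired cohomology. We cut it by smooth hyperplane sections until its dimension is $n+1$. By the weak Lefschetz theorem (\cite{KM}) this does not change $H^j[1/p]$ for $j\leq n$. Finally, every variety over $\overline{\FF}_p$ is defined over a finite field.
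\end{proof}

\begin{proof}[Proof of Corollary~\ref{IntroZip}]
By Lemma~\ref{Zips} the given $F$-zip has the form \eqref{StandardZip} for a datum of weight $n$. Let $M$ be the crystal of this datum, and let $X$ be as in Theorem~\ref{IntroCrystal}. Property (2) of that theorem allows us to apply the theorem of Mazur and Ogus (\cite{BO}~Theorem~8.26). It recovers the $F$-zip $H^n_{\rm dR}(X/k)=M/pM$ from the crystal $M$. Namely, put $M^i:=F^{-1}(p^iM)$. Then $C^i$ is the image of $M^i$, $D_i$ is the image of $p^{-i}F(M^i)$, and $\varphi_i$ is induced by $p^{-i}F$. For $M=M(\Sigma,s,w)$ this is \eqref{StandardZip}.
\end{proof}

\begin{remark}\label{EvenDegree}
For even $n\leq2\dim X$, the power of an ample class gives the further necessary condition $\nu(n/2)\geq1$. Our argument does not show that it is sufficient. The signs in the proof of Proposition~\ref{Invariants} no longer exclude the summands in which all $d_i$ are even, and these contain products of polarization classes.
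\end{remark}

\appendix
\section{Appendix on abelian CM fields}

For odd $p$ we call a number field $K$ \emph{good} if $K\subset\QQ(\zeta_m)$ for some $m$ such that $p$ does not divide $m[\QQ(\zeta_m):K]$. Then $p$ is unramified in $K$. A compositum of good fields with pairwise coprime values of $m$ is again good.

\begin{proposition}\label{Fields}
Let $h\geq1$.
\begin{enumerate}
\item[(1)] If $p>2$, there is a good CM field of degree $2h$ with exactly two primes over $p$, and these are exchanged by complex conjugation.
\item[(2)] If $p>2$, there is a good CM field of degree $2h$ in which $p$ is inert.
\item[(3)] If $p=2$, there is an abelian CM field of degree $2h$ with exactly two primes over $2$, and these are exchanged by complex conjugation.
\end{enumerate}
\end{proposition}

\begin{proof}
We first construct cyclic fields of prime power degree $r^a$, with $a\geq1$. For a prime $\ell\neq p$ with $\ell\equiv1\pmod{r^a}$, let $L$ be the subfield of $\QQ(\zeta_\ell)$ of degree $r^a$. Then $p$ is inert in $L$ if and only if $p$ is not an $r$-th power modulo $\ell$. The field $L$ is totally real if $(\ell-1)/r^a$ is even, and it is a CM field otherwise. For odd $p$ it is good if $p$ does not divide $(\ell-1)/r^a$.

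\medskip

\emph{Odd $r$.} We impose the following congruences on $\ell$:
\begin{itemize}
\item $\ell\equiv1+p^a\pmod{p^{a+1}}$ if $r=p$;
\item $\ell\equiv1\pmod{r^a}$ and $\ell\equiv-1\pmod p$ if $r\neq p$.
\end{itemize}
They specify an automorphism of a cyclotomic field $E\supset\QQ(\zeta_r)$ that fixes $\zeta_r$. The polynomial $T^r-p$ has no root in $E$, because $\QQ(p^{1/r})$ is not normal over $\QQ$. So the automorphism has an extension to $E(p^{1/r})$ that moves every root of this polynomial. By Chebotarev's theorem, infinitely many primes $\ell$ satisfy the congruences and do not have $p$ as an $r$-th power. For these, $L$ is totally real and $p$ is inert in $L$. If $p$ is odd, $L$ is good.

\medskip

\emph{$r=2$ and $p$ odd.} We take $\ell$ to be a quadratic non-residue modulo $p$. Then $p$ does not divide $\ell-1$, so $L$ is good. If $\ell$ or $p$ is congruent to $1$ modulo $4$, quadratic reciprocity shows that $p$ is a non-residue modulo $\ell$, so $p$ is inert in $L$. By Dirichlet's theorem we may also prescribe $\ell$ modulo $2^{a+1}$.
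\begin{itemize}
\item The choice $\ell\equiv1\pmod{2^{a+1}}$ gives a totally real field in which $p$ is inert.
\item The choice $\ell\equiv1+2^a\pmod{2^{a+1}}$ gives a CM field in which $p$ is inert, unless $a=1$ and $p\equiv3\pmod4$. In that case we use $\QQ(i)$, which is good and in which $p$ is inert.
\end{itemize}

\medskip

We now form composita, choosing all the primes $\ell$ distinct. Suppose that some Galois fields have pairwise coprime degrees and that each has only one prime over $p$. Then their compositum has only one prime over $p$, since the local degree is divisible by each of the degrees.

For (2), take the compositum of the CM field whose degree is the $2$-part of $2h$ with the totally real fields for the odd prime powers in $2h$.

For (1), the same construction gives a good totally real field $K^+$ of degree $h$ in which $p$ is inert. Choose a further prime $\ell\equiv-1\pmod{4p}$. Then $\QQ(\sqrt{-\ell})$ is good and $p$ splits in it. The field $K^+(\sqrt{-\ell})$ has the required properties.

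For (3), write $h=2^ah'$ with $h'$ odd. Let $K^+$ be the compositum of the maximal real subfield of $\QQ(\zeta_{2^{a+2}})$, in which $2$ is totally ramified, with the fields constructed above for the prime powers in $h'$. It is totally real and abelian of degree $h$, and it has one prime over $2$. As $2$ splits in $\QQ(\sqrt{-7})$, we may take $K^+(\sqrt{-7})$.
\end{proof}

\begin{thebibliography}{PWZ}

\bibitem[BO]{BO} P.~Berthelot, A.~Ogus, \emph{Notes on crystalline cohomology}, Princeton University Press, 1978.

\bibitem[De]{De} P.~Deligne, \emph{Cohomologie des intersections compl\`etes}, SGA~7~II, Expos\'e~XI, Lecture Notes in Math.~340, Springer, 1973.

\bibitem[DP]{DP} R.~van Dobben de Bruyn, M.~Paulsen, \emph{The construction problem for Hodge numbers modulo an integer in positive characteristic}, Forum Math.\ Sigma \textbf{8} (2020), e45.

\bibitem[Ho]{Ho} T.~Honda, \emph{Isogeny classes of abelian varieties over finite fields}, J.~Math.\ Soc.\ Japan \textbf{20} (1968), 83--95.

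\bibitem[KM]{KM} N.~Katz, W.~Messing, \emph{Some consequences of the Riemann hypothesis for varieties over finite fields}, Invent.\ Math.\ \textbf{23} (1974), 73--77.

\bibitem[Ma]{Ma} Yu.~I.~Manin, \emph{The theory of commutative formal groups over fields of finite characteristic}, Russian Math.\ Surveys \textbf{18} (1963), no.~6, 1--83.

\bibitem[MW]{MW} B.~Moonen, T.~Wedhorn, \emph{Discrete invariants of varieties in positive characteristic}, Int.\ Math.\ Res.\ Not.\ 2004, no.~72, 3855--3903.

\bibitem[Oo1]{Oo1} F.~Oort, \emph{Newton polygons and formal groups: conjectures by Manin and Grothendieck}, Ann.\ of Math.\ \textbf{152} (2000), 183--206.

\bibitem[Oo2]{Oo2} F.~Oort, \emph{A stratification of a moduli space of abelian varieties}, in: Moduli of abelian varieties, Progr.\ Math.~195, Birkh\"auser, 2001, 345--416.

\bibitem[PWZ]{PWZ} R.~Pink, T.~Wedhorn, P.~Ziegler, \emph{$F$-zips with additional structure}, Pacific J.~Math.\ \textbf{274} (2015), 183--236.

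\bibitem[Sch]{Sch} S.~Schreieder, \emph{On the construction problem for Hodge numbers}, Geom.\ Topol.\ \textbf{19} (2015), 295--342.

\bibitem[Se]{Se} J.-P.~Serre, \emph{Sur la topologie des vari\'et\'es alg\'ebriques en caract\'eristique $p$}, Symposium internacional de topolog\'ia algebraica, Mexico, 1958, 24--53.

\bibitem[ST]{ST} J.-P.~Serre, J.~Tate, \emph{Good reduction of abelian varieties}, Ann.\ of Math.\ \textbf{88} (1968), 492--517.

\bibitem[Ta]{Ta} J.~Tate, \emph{Classes d'isog\'enie des vari\'et\'es ab\'eliennes sur un corps fini (d'apr\`es T.~Honda)}, S\'eminaire Bourbaki 1968/69, Expos\'e~352.

\end{thebibliography}

\end{document}
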